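\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A (Non-existence of minimisers)}
\newtheorem*{theoremB}{Theorem B (Non-existence of prescribed asymptotics)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}

\title{Negatively curved manifolds without minimisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
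We construct a complete simply connected three-manifold of negative and bounded
sectional curvature which contains no complete area-minimising surface, and on
which every global minimiser of the Allen-Cahn equation with values between the
two wells is constant. We also show that for a generic complete metric of
curvature at most $-1$ on $\R^n$, $n\geq 3$, every properly immersed minimal
submanifold of dimension at least two accumulates on the whole sphere at
infinity. For such a metric the asymptotic Plateau problem is unsolvable in every
codimension, and no phase transition with prescribed asymptotic behaviour exists.
\end{abstract}

\section{Introduction}

We state two theorems in section \ref{results} and compare them with the known
existence theory in section \ref{motivation}.

\subsection{Setting and results}\label{results}

Let $M$ be a Cartan-Hadamard manifold, that is, a complete simply connected
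Riemannian manifold of sectional curvature $K\leq0$. We write $r$ for the distance
from a base point $o$ and $\p M$ for the sphere at infinity. The \emph{limit set}
of $Z\subset M$ is the set of its accumulation points in $\p M$.

A set $E$ of locally finite perimeter is called \emph{minimising} if no compactly
supported modification decreases its perimeter. By a \emph{complete
area-minimising hypersurface} we mean a non-empty boundary of a minimising set.
This covers the other usual homological notions, since an area-minimising cycle of
codimension one in $M$, with integer or mod $2$ coefficients, is a sum of such
boundaries (see \cite{Simon}).

A \emph{double-well potential} is a $C^2$ function $V\geq0$ with zeros $c_0<c_1$,
such that $V>0$ on $(c_0,c_1)$ and $V''(c_0),V''(c_1)>0$. The Allen-Cahn equation
\begin{equation}\label{AC}\Delta u-V'(u)=0\tag{AC}\end{equation}
is the Euler-Lagrange equation of the action
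\begin{equation}\label{W}
W_\Omega(u):=\int_\Omega\Big(\frac12|\nabla u|^2+V(u)\Big).\tag{W}
\end{equation}
A solution is a \emph{global minimiser} if it minimises $W_\Omega$ with respect to
its own boundary values on every bounded open set $\Omega$.

In dimension two, every geodesic of $M$ is a complete area-minimising hypersurface.
Our main result is that in dimension three there need not be any.

\begin{theoremA}
Let $V$ be a double-well potential and let $\omega$ be a positive function with
$\omega(r)\to\infty$ as $r\to\infty$. There exists a three-dimensional
Cartan-Hadamard manifold $M$, with $K<0$ everywhere and $K\geq-\omega(r)/r^2$
outside a compact set, such that:
\begin{itemize}
\item[(i)] $M$ contains no complete area-minimising surface;
\item[(ii)] the only global minimisers of \eqref{AC} with values in $[c_0,c_1]$
are the constants $c_0$ and $c_1$.
\end{itemize}
\end{theoremA}

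For $\omega(r)=r$ this manifold has bounded geometry. The second result concerns
the opposite regime, where the curvature is bounded away from zero but not from
below. Let $\mathcal M_n$ be the space of smooth metrics on $\R^n$ which have
$K\leq-1$ and for which the standard coordinates are normal coordinates at the
origin. Every $n$-dimensional Cartan-Hadamard manifold with $K\leq-1$ occurs in
$\mathcal M_n$. With the $C^\infty_{\rm loc}$ topology, $\mathcal M_n$ is completely
metrisable.

\begin{theoremB}
Let $n\geq3$. For all metrics in a dense $G_\delta$ subset of $\mathcal M_n$ the
following holds.
\begin{itemize}
\item[(i)] Let $2\leq k\leq n-1$. The support of every non-zero stationary
$k$-varifold has limit set equal to $\p M$. So does every connected, non-compact,
properly immersed $k$-dimensional submanifold with bounded mean curvature and
compact, possibly empty, boundary.
\item[(ii)] Let $V$ be any double-well potential. No bounded solution of
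\eqref{AC} has different limits at two points of $\p M$. A global minimiser with
values in $[c_0,c_1]$ that has the limit $c_0$ or $c_1$ at one point of $\p M$ is
constant.
\end{itemize}
\end{theoremB}

\subsection{Motivation}\label{motivation}

\subsubsection{The asymptotic Plateau problem}

The asymptotic Plateau problem asks for a complete area-minimising submanifold
whose limit set is a given submanifold of $\p M$. Anderson \cite{And82} solved it
in hyperbolic space, in all dimensions and codimensions. Gromov \cite{Gromov} and
Bangert and Lang \cite{BL} developed the theory in variable curvature; the latter
work covers Cartan-Hadamard manifolds that are bi-Lipschitz to one of pinched
negative curvature. Lang \cite{Lang} then treated Gromov-hyperbolic Cartan-Hadamard
manifolds of bounded geometry. Casteras, Holopainen and Ripoll \cite{CHR} allow
unbounded curvature, under a convexity condition at infinity which they verify when
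the curvature does not grow too quickly.

It is natural to ask how much of this is due to the sign of the curvature alone.
Theorems A and B show that neither of the two hypotheses in Lang's theorem can be
dropped. Without hyperbolicity there may be no minimiser at all. Without bounded
geometry, even when $K\leq-1$, the problem is generically unsolvable for every
datum, also among non-minimising solutions. Kleiner and Lang \cite{KL} need no
bounded geometry when the dimension of the minimiser equals the asymptotic rank of
the space. The manifolds of theorem B have rank one, so this has no counterpart
above the rank.

The theorems known to us that exclude all area-minimising surfaces rely on some
positivity of curvature \cite{SY,CCE}. We are not aware of an earlier example with
$K\leq0$.

\subsubsection{Minimisers of the Allen-Cahn equation}

Phase transitions with prescribed asymptotics exist in hyperbolic space by the work
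of Birindelli and Mazzeo \cite{BM} and of Pisante and Ponsiglione \cite{PP}. Mramor
constructed them on hyperbolic groups in a perturbative regime, where he also
derived solutions of the Plateau problem from them \cite{M1}. In \cite{M2}, which is
the starting point of this paper, he constructed them on visual hyperbolic graphs
of bounded degree that satisfy an isoperimetric inequality, and suggested that the
theory extends to manifolds.

A Cartan-Hadamard manifold with $K\leq-1$ is hyperbolic and visual and satisfies a
linear isoperimetric inequality. It thus has the analogues of all the hypotheses of
\cite{M2} except the bound on the degree. By theorem B, such an extension cannot do
without a condition of this kind. Theorem A is a Liouville theorem: it excludes
non-constant minimisers whatever their asymptotic behaviour.

\subsubsection{Connection to harmonic functions}

The Dirichlet problem at infinity for harmonic functions is solvable in pinched
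negative curvature \cite{And83,Sullivan}. Ancona \cite{Ancona} and Borb\'ely
\cite{Borbely} showed that it can fail when only $K\leq-1$ is assumed; see also
\cite{ATU}. Holopainen and Ripoll \cite{HR} extended Borb\'ely's example to minimal
graphs over $M$, which are hypersurfaces of $M\times\R$. Borb\'ely's manifold is
rotationally symmetric, so it contains totally geodesic area-minimising planes.

Our proof of theorem B uses the idea behind these examples, namely a convex warping
function that pushes everything sideways. Both of our constructions also use collars
that change the metric on a convex sphere while keeping the curvature negative.
Collars of a similar kind appear in the work of Chen, Erchenko and Gogolev
\cite{CEG}.

The mechanism behind theorem A is different. On a cone over a large round
two-sphere, a complete minimiser is asymptotic to the cone over a single great
circle. Monotonicity therefore bounds the length of its traces on spheres,
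independently of the size of the cone. We attach such a cone to a given ball by a
collar that realises a mixing diffeomorphism of the sphere. Seen from the ball,
every set of bounded perimeter then looks like a uniform mixture of the two phases,
and for such boundary values it is cheapest to have no interface inside the ball.

\subsection{Outline}

Section \ref{geometry} contains the geometric constructions, with one smoothing
argument postponed to the appendix. Section \ref{variational} collects the
variational tools. Theorem A is proved in section \ref{secA} and theorem B in
section \ref{secB}. These two sections are independent of each other.

\section{Negatively curved metrics}\label{geometry}

\subsection{Polar metrics and gluing}

Let $\Sp$ be the unit sphere of $\R^n$. A \emph{polar metric} is a smooth metric on
$\R^n$ of the form $dr^2+g_r$, where the $g_r$ are metrics on $\Sp$. Such a metric
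is complete. We write $B_r$ and $S_r$ for the balls and spheres around the origin
$o$. If $K\leq0$, the spheres are strictly convex and $\p M$ is identified with
$\Sp$. The sets $(R,\infty)\times O$, with $O\subset\Sp$ open, then give
neighbourhood bases for the points at infinity.

For any metric $dr^2+g_r$, the level sets of $r$ have second fundamental form
$\II=\frac12g_r'$. Write a unit decomposable two-vector as
$\sigma=\p_r\wedge X+\tau$, with $X$ and $\tau$ tangential. By the Riccati, Codazzi
and Gauss equations,
\begin{equation}\label{curv}
K(\sigma)=\big(\II^2-\tfrac12g_r''\big)(X,X)+\mathcal C(X,\tau)
+\big(R_r-\II\wedge\II\big)(\tau,\tau).
\end{equation}
Here $R_r$ is the curvature tensor of $g_r$, the bilinear form $\mathcal C$ is linear
in the tangential covariant derivative of $\II$, and $\II\wedge\II$ is the form
induced by $\II$ on two-vectors. If $g_r=h(r)^2g_*$ with $g_*$ of constant curvature
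one, then all sectional curvatures lie between $-h''/h$ and $(1-h'^2)/h^2$.

The following smoothing lemma is of a standard type. It is proved in the appendix.

\begin{lemma}[Gluing]\label{gluing}
Let $g=dr^2+g_r$ be a continuous metric on $(-a,a)\times\Sp$ which is smooth on
$\{r\leq0\}$ and on $\{r\geq0\}$, with $K<-b$ on both for some $b\geq0$. Suppose that
the one-sided second fundamental forms at $r=0$ satisfy $0<\II_-<\II_+$. Then for
all small $\eta>0$ there is a smooth metric $dr^2+g_r^\eta$ with $K<-b$, which
equals $g$ for $|r|\geq\eta$ and has $\II>0$ for $|r|\leq\eta$.
\end{lemma}

\subsection{Thin collars}

\begin{lemma}[Collar]\label{collar}
Let $g_0$ and $g_1\geq2g_0$ be metrics on $\Sp$. There is a constant $C$ such that
for every $\kappa\geq C$ there is a metric of the form $dr^2+\gamma_r$ on
$[0,l]\times\Sp$, with $l\leq C/\kappa$, $\gamma_0=g_0$ and $\gamma_l=g_1$, which
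satisfies
$$K\leq-\frac{\kappa^2}{C}\qquad\text{and}\qquad
\frac\kappa C\,\gamma_r\leq\II\leq\frac\kappa2\,\gamma_r .$$
The constant is uniform when $g_1$ varies in a $C^\infty$-bounded set.
\end{lemma}

\begin{proof}
Put $D:=g_1-g_0$ and choose $C_0$ with $D\leq C_0g_0$. Let $\gamma_r:=g_0+s(r)D$,
where
$$s(0)=0,\qquad s'=\kappa\,C_0^{-1}e^{C_0(s-1)},$$
and let $l$ be the time at which $s$ reaches $1$. On $[0,l]$ the speed $s'$ is
comparable to $\kappa$ and at most $\kappa/C_0$. Since $\II=\frac12s'D$ and
$\frac12\gamma_r\leq D\leq C_0\gamma_r$, this gives the bounds on $l$ and $\II$.
Moreover $s''=C_0s'^2$, so
$$\II^2-\tfrac12\gamma_r''=s'^2\big(\tfrac14D\gamma_r^{-1}D-\tfrac12C_0D\big)
\leq-\tfrac14C_0s'^2D.$$
In \eqref{curv}, the first term and the term $-\II\wedge\II$ are thus negative of
order $\kappa^2$. The term $\mathcal C$ is $O(\kappa)$ and $R_r$ is bounded.
\end{proof}

\subsection{A warped half-space}

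On the upper half-space with coordinates
$(x,z,y)\in\R\times\R^{n-2}\times(0,\infty)$ consider the metric
\begin{equation}\label{model}
\hat g:=\frac{dx^2+dy^2+\Phi(x-Ay^2)^2\,|dz|^2}{y^2},
\end{equation}
where $A>0$ and $\Phi:\R\to[1,\infty)$ is smooth, non-decreasing and convex. It is a
warped product over the hyperbolic plane, with warping function
$f:=\Phi(x-Ay^2)/y$. We put $q:=(\Phi'/\Phi)(x-Ay^2)\geq0$.

\begin{lemma}\label{warped}
The metric $\hat g$ is complete, has $K\leq-1$, and its vertical lines are
geodesics. Let $\varphi=x+\psi(y)$. The Hessian of $\varphi$ is diagonal on the
tangent spaces of its level sets. It has the value $\alpha$ on the unit vector in the
$(x,y)$-plane and the value $\beta$ on all unit vectors in the $z$-directions, where
\begin{equation}\label{ab}
\alpha=\frac{y^2\psi''}{1+\psi'^2}-y\psi',\qquad
\beta=-y\psi'+y^2q\,(1-2Ay\psi').
\end{equation}
Furthermore, $|\nabla\varphi|=y\sqrt{1+\psi'^2}$ and
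$\Delta\varphi=y^2\psi''+(n-2)\beta$.
\end{lemma}

\begin{proof}
The metric dominates the hyperbolic one, so it is complete. The planes
$\{z=\text{const}\}$ are totally geodesic and hyperbolic. By the curvature formulas
for warped products \cite{BO}, $K\leq-1$ follows if $|\nabla f|\geq f$ and if
$f''\geq f$ along unit speed geodesics of the hyperbolic plane. The first condition
holds because
$$|\nabla\log f|^2=y^2q^2+(1+2Ay^2q)^2.$$
For the second, put $w:=x^2+y^2$. The vector $v=(v_0,v_1,v_2):=(1,x,w)/y$ satisfies
$v''=v$ along such geodesics. The function $U(x,w):=\Phi(x+Ax^2-Aw)$ is convex, and
$f=v_0\,U(v_1/v_0,v_2/v_0)$. Thus $f=F(v)$ with $F$ convex and homogeneous of degree
one, and $f''\geq dF(v'')=dF(v)=f$.

In the $z$-directions, the Hessian of a function of $(x,y)$ is
$\langle\nabla\varphi,\nabla\log f\rangle=\beta$ times the metric, and there are no
mixed terms. On the hyperbolic plane it is
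$$\psi''dy^2+y^{-1}(dy\otimes d\varphi+d\varphi\otimes dy)-y^{-1}\psi'(dx^2+dy^2).$$
The remaining formulas follow.
\end{proof}

\section{The variational problems}\label{variational}

\subsection{Minimising sets and minimal solutions}

For a minimising set $E$, we let $\p E$ be the support of its perimeter measure. We
use three standard local results. The first two can be found in \cite{Simon,Maggi}.
The third combines the convergence theorem of Modica \cite{Modica79,Modica87} with
the density estimates of Caffarelli and C\'ordoba \cite{CC}; see \cite{Valdinoci}
for variable coefficients. In (F2) and (F3), the open sets $\Omega_j$ exhaust a
manifold $\Omega$ and the metrics $g_j$ converge to $g$ in $C^\infty_{\rm loc}(\Omega)$.

\begin{itemize}
\item[(F1)] In dimension three, $\p E$ is a smooth embedded minimal surface.
\item[(F2)] Let $E_j$ be minimising in $(\Omega_j,g_j)$. A subsequence converges in
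$L^1_{\rm loc}$ to a set $E$ that is minimising in $(\Omega,g)$. The boundaries
converge as varifolds, and every limit in $\Omega$ of points of $\p E_j$ lies in
$\p E$.
\item[(F3)] Let $\varepsilon_j\to0$, and let $u_j:\Omega_j\to[c_0,c_1]$ minimise
$\int\frac{\varepsilon_j}2|\nabla u|^2+\varepsilon_j^{-1}V(u)$ in $(\Omega_j,g_j)$
under compactly supported variations. There is a set $E$, minimising in
$(\Omega,g)$, such that a subsequence converges to $c_1$ in $E$ and to $c_0$ outside
$E$, uniformly on compact subsets of $\Omega\setminus\p E$.
\end{itemize}

\subsection{Two maximum principles}

The first lemma is a form of White's maximum principle \cite{White}. We say that a
varifold has mean curvature at most $\Lambda$ if its first variation along every
compactly supported vector field $X$ is bounded by $\Lambda\int|X|$.

\begin{lemma}\label{maxprinciple}
Let $Z$ be the support of a $k$-varifold with mean curvature at most $\Lambda$ near
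a point $p\in Z$. Let $\varphi$ be smooth, and suppose that
$\tr_P\Hess\varphi>\Lambda|\nabla\varphi(p)|$ for every $k$-plane
$P\subset\ker d\varphi(p)$. Then $\varphi|_Z$ has no local maximum at $p$.
\end{lemma}

\begin{proof}
Suppose that it has one. After subtracting $d(p,\cdot)^4$ we may assume that the
maximum is strict. By compactness of the Grassmannian there is an $L>0$ such that
$$\tr_P\Hess\varphi+L|\nabla^P\varphi|^2>\Lambda|\nabla\varphi|$$
for all $k$-planes $P$ at all points near $p$. Let
$\zeta(t):=e^{Lt}\max\{t-t_0,0\}^2$, with $t_0$ slightly smaller than $\varphi(p)$.
On $Z$, the field $X:=\zeta(\varphi)\nabla\varphi$ is compactly supported in a small
ball around $p$, so it may be used as a variation. As $\zeta'\geq L\zeta$, we have
$\dv_PX>\Lambda|X|$ wherever $\varphi>t_0$. This contradicts the bound on the first
variation.
\end{proof}

Taking $\varphi=r^2$ shows that \emph{the support of a stationary varifold in a
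Cartan-Hadamard manifold cannot meet $B_r$ without meeting $S_r$}.

The second lemma uses a reflection argument that also appears in \cite{M2}.

\begin{lemma}\label{reflection}
Let $u:M\to[c_0,c_1]$ be a global minimiser and let $i\in\{0,1\}$. Suppose that
$\sup_{S_r}|u-c_i|\to0$ along a sequence of radii tending to infinity. Then
$u\equiv c_i$.
\end{lemma}

\begin{proof}
Let $i=1$; the other case is symmetric. Let $\eta>0$ be so small that $V$ is strictly
decreasing on $[c_1-2\eta,c_1]$, and take a radius with $u\geq c_1-\eta$ on $S_r$.
On the set $B_r\cap\{u<c_1-\eta\}$, replace $u$ by $\min\{c_1,\,2(c_1-\eta)-u\}$.
This increases neither $|\nabla u|$ nor $V(u)$. It strictly decreases $V(u)$ where
$c_1-2\eta<u<c_1-\eta$. By minimality and continuity, $u\geq c_1-\eta$ in $B_r$. Now
let $r\to\infty$ and $\eta\to0$.
\end{proof}

\section{A manifold without minimisers}\label{secA}

In this section $n=3$. We say that a metric $dr^2+g_r$ has a \emph{conical end} of
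slope $c>1$ if it equals $dr^2+h(r)^2g_*$ for large $r$, where $g_*$ is a metric of
constant curvature one on $\Sp$, and
$$h'>1,\qquad h''>0,\qquad
s^{-1}h(sr)\to cr\ \text{ in }C^\infty_{\rm loc}(0,\infty)\ \text{ as }s\to\infty.$$
On such an end $K<0$ and $K=O(r^{-2})$.

\subsection{Minimisers on a conical end}

\begin{lemma}\label{density}
Let $E$ be minimising in a conical end $\{r>r_0\}$, and let $\Sigma:=\p E$. Then for
$r_0<r_1<r_2$,
$$h'(r_1)\,\area\big(\Sigma\cap\{r_1<r<r_2\}\big)\leq\pi h(r_2)^2 .$$
\end{lemma}

The constant $\pi$ does not depend on the slope. This is where the dimension is used.

\begin{proof}
For regular values $t$ of $r|_\Sigma$ put
$P(t):=\int_{\Sigma\cap S_t}|\nabla^\Sigma r|$. The field $X=h\,\p_r$ satisfies
$\nabla X=h'\,\mathrm{Id}$. Apply the divergence theorem to $X$ and to $X/h^2$ on the
minimal surface $\Sigma_{12}:=\Sigma\cap\{t_1<r<t_2\}$. This gives the usual
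monotonicity identities
\begin{align}
h(t_2)P(t_2)-h(t_1)P(t_1)&=2\int_{\Sigma_{12}}h',\label{mon1}\\
\frac{P(t_2)}{h(t_2)}-\frac{P(t_1)}{h(t_1)}
&=2\int_{\Sigma_{12}}\frac{h'}{h^2}\,|\nabla^\perp r|^2.\label{mon2}
\end{align}
In particular $P/h$ is non-decreasing. Comparing $E$ with $E\setminus\{T<r<2T\}$
gives $\area(\Sigma\cap\{T<r<2T\})\leq8\pi h(2T)^2$. By the coarea formula, $P/h$ is
therefore bounded. Let $\Theta$ be its limit.

Rescale by a sequence $T\to\infty$. The metrics converge to the cone
$dr^2+c^2r^2g_*$ on $\{r>0\}$. By (F2), a subsequence of the rescaled sets converges
to a minimising set in this cone. The integral in \eqref{mon2} converges at infinity,
so $\nabla^\perp r=0$ on the boundary of the limit. By (F1), this boundary is the
cone over a disjoint union $\Gamma$ of simple closed curves in $(\Sp,g_*)$. These
curves are geodesics, since the cone is minimal. Any two great circles intersect, so
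$\Gamma$ is empty or a single great circle.

Averaging $P/h$ over $[T,2T]$ and using the convergence of varifolds, we find that
$\Theta$ is the length of $\Gamma$. Hence $P\leq2\pi h$ everywhere. Insert this into
\eqref{mon1} and let $t_1\downarrow r_1$, $t_2\uparrow r_2$.
\end{proof}

\subsection{Mixing the sphere}

\begin{lemma}\label{mixing}
The round two-sphere has a sequence of smooth area-preserving diffeomorphisms
$\Xi_j$ such that, for every $f\in L^2$, the functions $f\circ\Xi_j$ converge weakly
to the mean of $f$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the closure, in the weak operator topology, of the set of
operators $f\mapsto f\circ\Xi$ with $\Xi$ a smooth area-preserving diffeomorphism. It
is metrisable. It is closed under products, because multiplication is separately
continuous.

Consider the twist that rotates each circle $\{x_3=\text{const}\}$ by the angle
$jx_3$. By the Riemann-Lebesgue lemma, the corresponding operators converge to the
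orthogonal projection $P_3$ onto the functions of $x_3$. Thus $P_3\in\mathcal G$, and
likewise $P_1\in\mathcal G$. By von Neumann's theorem on alternating projections,
$(P_1P_3)^m$ converges to the projection onto the intersection of the two ranges,
which consists of the constants. This projection therefore lies in $\mathcal G$.
\end{proof}

\subsection{Main lemma}

\begin{lemma}[Main lemma]\label{mainA}
Let $c>1$ and let $g_*$ be a metric of constant curvature one on $\Sp$. Let $h_0$ be
smooth on $(0,4]$, with $h_0(r)=cr$ on $(0,2]$ and $h_0''>0$ on $(2,4]$. There is a
smooth metric $\gamma=dr^2+\gamma_r$ on $\R^3\setminus\{o\}$ such that:
\begin{itemize}
\item[(a)] $\gamma=dr^2+h_0^2g_*$ for $r\leq3$;
\item[(b)] $\gamma$ has $K<0$ for $r>2$, and it has a conical end;
\item[(c)] if $E$ is minimising in $(\R^3\setminus\{o\},\gamma)$, then
$\p E\cap S_1=\varnothing$.
\end{itemize}
\end{lemma}

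\begin{proof}
Let $\Xi_j$ be given by lemma \ref{mixing} for $(\Sp,g_*)$, and write $|D|$ for the
$g_*$-area of $D\subset\Sp$. We construct metrics $\gamma^j$ that satisfy (a) and (b),
and show that (c) holds for large $j$.

\medskip\noindent
\emph{Part 1: the metrics.} Fix $j$. Choose $\ell$ so large that
$g_1:=\ell^2\,\Xi_j^*g_*$ is at least twice $g_0:=h_0(4)^2g_*$. For large $\kappa$,
attach the collar of lemma \ref{collar} to $dr^2+h_0^2g_*$ along $S_4$. It ends at a
radius $r_*\leq4+C/\kappa$. For $r\geq r_*$ use the metric
$dr^2+h(r)^2\,\Xi_j^*g_*$, with
$$h(r):=\Big(\tfrac34\ell^2+\big(\tfrac12\ell+2\kappa\ell(r-r_*)\big)^2\Big)^{1/2}.$$
Then $h(r_*)=\ell$, $h'(r_*)=\kappa\ell$, $h'<2\kappa\ell$ and $h''>0$. So this is a
conical end, and $\II=\kappa g_1$ on its inner boundary. For large $\kappa$, the
second fundamental form jumps upwards at both junctions. We smooth them by lemma
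\ref{gluing} with a width $\eta<1/(2\kappa)$ and call the result $\gamma^j$. The
metrics on the spheres increase with $r$.

Let $r_1<r_2$ be the radii at which $h=2\ell$ and $h=3\ell$. Both $r_1-r_*$ and
$r_2-r_1$ are at least $1/(2\kappa)$, and $r_2-r_*\leq2/\kappa$. The constants $C$ and
$\ell$ do not depend on $\kappa$, so we can fix $\kappa\geq j$ with
\begin{equation}\label{thin}
18\pi\ell\,(r_2-4+\eta)\leq1/j.
\end{equation}

\medskip\noindent
\emph{Part 2: a trace of bounded length.} Let $E_j$ be minimising for $\gamma^j$. By
lemma \ref{density}, the area of $\p E_j$ between $r_1$ and $r_2$ is at most
$9\pi\ell/\kappa$. By the coarea formula there is a $\rho\in(r_1,r_2)$ such that
$\p E_j$ meets $S_\rho$ transversally, in curves of total length at most $18\pi\ell$.
Let
$$D_j:=\{\theta\in\Sp\ |\ (\rho,\theta)\in E_j\}.$$
Since $h(\rho)\geq2\ell$, the set $\Xi_j(D_j)$ has perimeter at most $9\pi$ in
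$(\Sp,g_*)$.

\medskip\noindent
\emph{Part 3: comparison.} We compare $E_j$ with the two sets that agree with it
outside $B_\rho$, equal $[4-\eta,\rho]\times D_j$ in the layer
$\{4-\eta\leq r\leq\rho\}$, and are empty or full inside $B_{4-\eta}$. These
modifications reach the puncture. They are nevertheless allowed, since cutting them
off at a small radius $t$ costs at most $4\pi c^2t^2$. The wall
$[4-\eta,\rho]\times\p D_j$ has area at most $1/j$ by \eqref{thin}. Therefore
$$\Per(E_j;\{0<r<\rho\})\leq h_0(4)^2\min\{|D_j|,\,4\pi-|D_j|\}+1/j.$$
For $t<4-\eta$ let $T_{j,t}\subset\Sp$ be the trace of $E_j$ on $S_t$. For almost
every $\theta\in T_{j,t}\triangle D_j$, the segment $(t,\rho)\times\{\theta\}$
crosses $\p E_j$. Radial projection onto $S_t$ does not increase area. Hence
\begin{equation}\label{key}
\Per(E_j;\{0<r<t\})+h_0(t)^2\,|T_{j,t}\triangle D_j|
\leq h_0(4)^2\min\{|D_j|,\,4\pi-|D_j|\}+1/j.
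\end{equation}

\medskip\noindent
\emph{Part 4: the limit.} Suppose that $\p E_j$ meets $S_1$ for infinitely many $j$.
By (F2), a subsequence converges on $\{0<r<4\}$ to a minimising set $E$ whose
boundary meets $S_1$. We may assume that for almost every $t<4$ the traces $T_{j,t}$
converge in $L^1$ to the trace $T_t$ of $E$.

By part 2 and the compactness of sets of bounded perimeter, we may also assume that
$\Xi_j(D_j)$ converges in $L^1$ to a set $D$. As $\Xi_j$ preserves area,
$\mathbf 1_{D_j}-\mathbf 1_D\circ\Xi_j\to0$ in $L^2$. By lemma \ref{mixing},
$\mathbf 1_{D_j}$ thus converges weakly to the constant $\vartheta:=|D|/4\pi$. It
follows that $|D_j|\to4\pi\vartheta$ and, for almost every $t$,
$$|T_{j,t}\triangle D_j|\to(1-\vartheta)|T_t|+\vartheta\,(4\pi-|T_t|)
\geq4\pi\min\{\vartheta,1-\vartheta\}.$$
Passing to the limit in \eqref{key} gives
$$\Per(E;\{0<r<t\})\leq4\pi\min\{\vartheta,1-\vartheta\}\,
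\big(h_0(4)^2-h_0(t)^2\big).$$
Letting $t\uparrow4$ shows that $E$ has no boundary in $\{0<r<4\}$, which is a
contradiction.
\end{proof}

\subsection{Proof of theorem A}

We construct polar metrics $g^j$ with $K<0$ and with conical ends, together with radii
$s_j\to\infty$. Start from $g^1:=dr^2+(2r-\arctan r)^2g_{\Sp}$, where $g_{\Sp}$ is the
round metric, and put $s_0:=2$.

Suppose that $g^j$ has the end $dr^2+h^2g_*$ of slope $c$. Choose $h_0$ and $\gamma$
as in the main lemma for this $c$ and $g_*$. Let $\zeta$ be a cut-off function on
$[2,3]$ which equals $1$ on $[2,\frac52]$ and $0$ near $3$. For large $s$ define a
polar metric $\gamma^{(s)}$ as follows.
\begin{itemize}
\item For $r\leq2$ it is the ball of radius $2s$ of $g^j$, scaled by $1/s$.
\item For $2\leq r\leq3$ it is $dr^2+h_s^2g_*$, where
$h_s(r):=h_0(r)+\zeta(r)\big(s^{-1}h(sr)-cr\big)$.
\item For $r\geq3$ it is $\gamma$.
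\end{itemize}
This metric is smooth. On $[2,\frac52]$ we have $h_s''=h_0''+s\,h''(sr)>0$. On
$[\frac52,3]$ the function $h_0''$ is bounded away from zero, so $h_s''>0$ for large
$s$. Also $h_s'>1$ for large $s$. Hence $\gamma^{(s)}$ has $K<0$. Moreover,
$\gamma^{(s)}\to\gamma$ in $C^\infty_{\rm loc}(\R^3\setminus\{o\})$, and
$K\geq-C_j/r^2$ on $\{r\geq2\}$ with $C_j$ independent of $s$.

Let $g^{j+1}$ be $\gamma^{(s)}$ scaled by $s$. It has a conical end and agrees with
$g^j$ on $B_{2s}$. If $s$ is large enough, it has the following properties.
\begin{itemize}
\item[(1)] $K\geq-\omega(r)/r^2$ for $r\geq2s$.
\item[(2)] No set that is minimising in $B_{s^2}$ has a boundary point on $S_s$.
\item[(3)] Every minimiser of \eqref{W} in $B_{s^2}$ with values in $[c_0,c_1]$ is
within $1/j$ of one and the same well on all of $S_s$.
\end{itemize}
Property (1) holds because $\omega\to\infty$. If (2) failed along a sequence
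$s\to\infty$, we could scale by $1/s$ and apply (F2) on $\R^3\setminus\{o\}$. The
limit would contradict part (c) of the main lemma. If (3) failed, we could apply (F3)
in the same way with $\varepsilon=1/s$. By (c), the connected sphere $S_1$ lies in a
single phase of the limit, so the convergence to a well would be uniform on $S_1$.
This is again a contradiction.

Fix such an $s=s_j\geq s_{j-1}^2$. All later metrics agree with $g^{j+1}$ on
$B_{2s_{j+1}}\supset B_{s_j^2}$. The $g^j$ therefore converge to a polar metric with
$K<0$, which satisfies the lower curvature bound by (1).

The boundary of a minimising set misses every $S_{s_j}$ by (2). It is then empty by
the observation following lemma \ref{maxprinciple}, which proves (i). Part (ii)
follows from (3) and lemma \ref{reflection}, after passing to a subsequence along
which the well is fixed.\qed

\section{Controlling the asymptotics}\label{secB}

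In this section $n\geq3$.

\subsection{Barriers}

\begin{definition}\label{barrier}
Let $O\subset\Sp$ be open, with $O$ and $Q:=\Sp\setminus O$ non-empty, and let
$\Lambda\geq1$. A \emph{$\Lambda$-barrier for $O$} consists of radii
$\Lambda\leq r_0<r_1<r_2$ and a smooth function $\varphi$ on a neighbourhood of
$N:=[r_0,r_2]\times Q$, such that:
\begin{itemize}
\item[(a)] $\varphi<2$ on $N$, $\varphi>-2$ on $\{r_1\}\times Q$, and
$\varphi<-2-\Lambda$ on $\{r_0,r_2\}\times Q$;
\item[(b)] on $N$ we have $d\varphi\neq0$, $\Delta\varphi>\Lambda$, and
$\tr_P\Hess\varphi>\Lambda|\nabla\varphi|$ for every subspace
$P\subset\ker d\varphi$ of dimension at least two.
\end{itemize}
\end{definition}

These are strict inequalities on a compact set. The metrics that admit a
$\Lambda$-barrier for $O$ therefore form an open subset of $\mathcal M_n$.

\begin{proposition}\label{mainB}
Let $g$ be a polar metric with $K<-1$, let $O$ be as above, and let
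$R\geq\Lambda\geq1$. There is a metric in $\mathcal M_n$ which equals $g$ on $B_R$ and
admits a $\Lambda$-barrier for $O$.
\end{proposition}

\begin{proof}
Using a stereographic projection from a point of $O$, followed by a dilation,
identify $\Sp$ with $\R^{n-1}\cup\{\infty\}$ so that
$Q\subset\{|(x,z)|\leq\frac12\}$. We regard this as the boundary of the upper
half-space.

\medskip\noindent
\emph{Part 1: a convex body with a horospherical face.} Let $\Theta\geq1$ be smooth,
with $\Theta(t)=1$ for $t\leq1$ and $\Theta(t)=t$ for $t\geq2$. With $p=(x,z,y)$, put
$$\rho:=\frac{y}{\Theta(|p|^2)},\qquad\bar g:=\frac{|dp|^2}{\Theta(|p|^2)^2}.$$
The hyperbolic metric is $\rho^{-2}\bar g$. Near $\infty$, the inversion
$p\mapsto p/|p|^2$ turns $\rho$ into $y$ and $\bar g$ into the Euclidean metric. So
both extend smoothly to the compactified half-space, and $|d\rho|_{\bar g}=1$ on its
boundary $\Sp$.

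For small $\delta$, the set $\Omega_\delta:=\{\rho\geq\delta\}$ is a compact ball
contained in $\{y\geq\delta\}$. By the formula for a conformal change, the hyperbolic
principal curvatures of $\p\Omega_\delta$ are
$|d\rho|_{\bar g}+O(\delta)=1+O(\delta)$. In particular $\Omega_\delta$ is convex.
Identify $\p\Omega_\delta$ with $\Sp$ along the $\bar g$-gradient lines of $\rho$.
Then $\bar g|_{\p\Omega_\delta}\to\bar g|_{\Sp}$ smoothly as $\delta\to0$. Under this
identification, $Q$ corresponds to the horospherical piece $Q\times\{y=\delta\}$.

Fix $\ell$ with $\ell^2\bar g|_{\Sp}\geq3g_{R+1}$, where $g_{R+1}$ is the metric on
$S_{R+1}$, and put $\kappa:=1/(\ell\delta)$. Multiply the hyperbolic metric by
$\kappa^{-2}$. Then $\p\Omega_\delta$ has the induced metric
$g_1:=\ell^2\bar g|_{\p\Omega_\delta}$, and its principal curvatures are
$\kappa(1+O(\delta))$.

\medskip\noindent
\emph{Part 2: the metric.} Apply lemma \ref{collar} to $g_{R+1}$ and $g_1$. Its
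constant is uniform as $\delta\to0$. Fix $\delta$ so small that $\kappa>\Lambda$, that
the collar has $K<-1$, and that the second fundamental form jumps upwards both from
$S_{R+1}$ to the collar and from the collar to $\p\Omega_\delta$.

Let $a$ be the maximum of $x$ on $\Omega_\delta$. Choose $A>0$ with
$\frac34A\delta^2\geq a+3$, and put $\chi_0:=a+1-A\delta^2$. Let $\mu$ be smooth and
convex, with $\mu=0$ on $(-\infty,0]$ and $\mu'=1$ on $[1,\infty)$. In \eqref{model}
take
$$\Phi(\chi):=e^{L\mu(\chi-\chi_0)},$$
where $L>0$ will be chosen last. On $\Omega_\delta$ we have $x-Ay^2\leq\chi_0-1$, so
$\hat g$ is hyperbolic near $\Omega_\delta$. If $|x|\leq1$ and $y\leq\delta/2$, then
$x-Ay^2\geq\chi_0+1$, so $q=L$.

Glue the ball $B_{R+1}$, the collar, and the exterior of $\Omega_\delta$ with the
metric $\kappa^{-2}\hat g$. By lemma \ref{warped} and convexity, the normal
exponential map identifies this exterior with $[0,\infty)\times\Sp$. After smoothing
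the two junctions by lemma \ref{gluing}, we obtain a polar metric with $K<-1$ which
equals $g$ on $B_R$. We smooth so thinly that the region
$\{(x,z)\in Q,\ y\leq3\delta/4\}$ and a neighbourhood of it are not affected. In this
region the radial lines are the vertical lines, and $r=\text{const}-\kappa^{-1}\log y$.

\medskip\noindent
\emph{Part 3: the barrier.} Put $m:=4(\Lambda+4)/\delta$. Choose a smooth function
$\psi$ on $(0,\delta]$ with
$$\psi'=-m\ \text{ on }[\delta/2,\delta],\qquad
\psi'\leq\frac1{4Ay}\ \text{ everywhere},\qquad
\psi'=\frac1{4Ay}\ \text{ on }(0,\delta/4].$$
Then $\psi\to-\infty$ as $y\to0$, and $\psi$ attains its maximum at some
$y_1<\delta/2$. Normalise this maximum to be zero. At $y_0:=3\delta/4$ we have
$\psi\leq-\Lambda-4$. Choose $y_2<y_1$ with $\psi(y_2)\leq-\Lambda-4$. Let $r_i$ be
the radius corresponding to $y_i$, and let $\varphi:=x+\psi(y)$. Since
$|x|\leq\frac12$ on $N$, condition (a) holds.

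We check (b) with lemma \ref{warped}. Passing from $\hat g$ to $\kappa^{-2}\hat g$
multiplies the traces of the Hessian by $\kappa^2$ and $|\nabla\varphi|$ by $\kappa$.
When $\beta\geq0$, the $\hat g$-trace of the Hessian on any subspace of
$\ker d\varphi$ of dimension at least two is at least $\beta+\min\{\alpha,\beta\}$.

For $\delta/2\leq y\leq y_0$, formula \eqref{ab} gives $\alpha=my$ and
$\beta\geq my\geq2(\Lambda+4)$, while $|\nabla\varphi|_{\hat g}\leq2my$. As
$\kappa>\Lambda$, condition (b) holds there for every $L$.

For $y_2\leq y\leq\delta/2$, we have $1-2Ay\psi'\geq\frac12$ and $q=L$. Hence
$$\beta\geq\frac{Ly_2^2}{2}-\frac1{4A}.$$
The quantities $\alpha$, $y^2\psi''$ and $|\nabla\varphi|_{\hat g}$ are bounded on this
interval, independently of $L$. So (b) holds once $L$ is large.
\end{proof}

\subsection{Proof of theorem B}

Every metric in $\mathcal M_n$ is a limit of its rescalings by factors slightly less
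than one, and these have $K<-1$. Proposition \ref{mainB}, with $R$ arbitrarily large,
then shows that the open set of metrics with a $\Lambda$-barrier for $O$ is dense.
Let $O$ run through a countable base of $\Sp$ consisting of non-empty proper open
subsets, and let $\Lambda$ run through the positive integers. By Baire's theorem, the
metrics that admit all these barriers form a dense $G_\delta$ set. Fix one of them.

\medskip\noindent
\emph{Proof of (i).} Let $Z$ be the support of the varifold or the image of the
submanifold. Suppose that its limit set is not all of $\p M$. Then $Z$ is disjoint
from $[R,\infty)\times O$ for some $R$ and some $O$ in the base. Increase $R$ so that
$B_R$ contains the boundary of the submanifold, if there is one, and so that $Z$
meets $B_R$. Then $Z$ meets every sphere $S_r$ with $r\geq R$. For a stationary
varifold this follows from the observation after lemma \ref{maxprinciple}. For the
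submanifold it follows because $Z$ is connected and unbounded.

Take a $\Lambda$-barrier for $O$, with $\Lambda$ larger than $R$ and than the bound
on the mean curvature. The set $Z$ meets $\{r_1\}\times Q$. By (a), the maximum of
$\varphi$ on the compact set $Z\cap N$ is attained at a point $p$ with
$r_0<r(p)<r_2$. Near $p$ the set $Z$ is contained in $N$, because it avoids
$[R,\infty)\times O$. So $\varphi|_Z$ has a local maximum at $p$. This contradicts
(b) and lemma \ref{maxprinciple}.

\medskip\noindent
\emph{Proof of (ii).} Let $u$ be a bounded solution with limit $c$ at some point of
$\p M$. Choose $C>0$ with $|u-c|\leq C$ and $|\Delta u|\leq C$. Given $\varepsilon>0$,
there are $R$ and $O$ such that $|u-c|\leq\varepsilon$ on
$[R,\infty)\times\overline O$. Take a $\Lambda$-barrier for $O$ with $\Lambda\geq R$,
and consider on $N$ the two functions
$$v_\pm:=\pm(u-c)-\frac{C}{\Lambda}\,(2-\varphi).$$
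They are strictly subharmonic by (b). By (a), they are negative on
$\{r_0,r_2\}\times Q$ and at most $\varepsilon$ on $[r_0,r_2]\times\p Q$. Hence
$v_\pm\leq\varepsilon$ on $N$, and (a) gives
$$|u-c|\leq\varepsilon+4C/\Lambda\quad\text{on the whole sphere }S_{r_1}.$$
Thus $\sup_{S_r}|u-c|\to0$ along a sequence of radii tending to infinity. Every
geodesic ray from $o$ crosses all these spheres, so $u$ cannot have a limit other than
$c$ at any point of $\p M$. The last assertion follows from lemma
\ref{reflection}.\qed

\begin{remark}
We have not been able to decide whether theorem A holds in dimensions $n\geq4$, or
with $K\leq-1$. The proof of lemma \ref{density} fails in higher dimensions, because
round spheres of dimension at least three contain embedded minimal hypersurfaces other
than equators. Theorem B does not say whether its manifolds contain complete
area-minimising hypersurfaces. It says that any such hypersurface accumulates
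everywhere at infinity.
\end{remark}

\appendix

\section{Smoothing a convex junction}

\begin{proof}[Proof of lemma \ref{gluing}]
Extend the two halves of $g_r$ smoothly across $r=0$, to families $g_r^-$ and $g_r^+$.
Write $g_r^+-g_r^-=r\,k_r$, where $k_r$ is smooth and $k_0=2(\II_+-\II_-)>0$. Choose a
smooth function $\mu_1$ with $\mu_1(t)=\max\{t,0\}$ for $|t|\geq1$ and $\mu_1''>0$ on
$(-1,1)$. Put
$$\mu(r):=\eta\,\mu_1(r/\eta),\qquad g_r^\eta:=g_r^-+\mu(r)\,k_r .$$
This agrees with $g_r$ for $|r|\geq\eta$.

For $|r|\leq\eta$ let $\theta:=\mu'(r)\in[0,1]$ and
$\II_\theta:=(1-\theta)\II_-+\theta\,\II_+$. Then $g_r^\eta=g_0+O(\eta)$ and
$\II=\II_\theta+O(\eta)$, together with their tangential derivatives. In particular
$\II>0$ for small $\eta$. Also
$$(g_r^\eta)''=(1-\theta)(g^-)''_0+\theta\,(g^+)''_0+\mu''k_r+O(\eta).$$
Let $F_\theta(\sigma)$ be the right-hand side of \eqref{curv}, evaluated with the
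metric $g_0$, the form $\II_\theta$ and the second derivative
$(1-\theta)(g^-)''_0+\theta\,(g^+)''_0$. For small $\eta$, the curvature of the new
metric satisfies
\begin{equation}\label{glue}
K(\sigma)\leq F_\theta(\sigma)-\tfrac14\mu''(r)\,k_0(X,X)+O(\eta).
\end{equation}
By hypothesis $F_0<-b$ and $F_1<-b$. If $X=0$, then
$F_\theta(\sigma)\leq F_0(\sigma)<-b$, because $\II_\theta\geq\II_->0$. By compactness
there is an $\epsilon>0$ such that $F_\theta(\sigma)\leq-b-\epsilon$ unless both
$|X|\geq\epsilon$ and $\epsilon\leq\theta\leq1-\epsilon$. In the remaining case,
$\mu''(r)$ is at least a positive constant times $1/\eta$, while $F_\theta$ is bounded.
In both cases \eqref{glue} gives $K<-b$ for small $\eta$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{Ancona} A.~Ancona, \emph{Convexity at infinity and Brownian motion on
manifolds with unbounded negative curvature}, Rev. Mat. Iberoamericana \textbf{10}
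(1994).

\bibitem{And82} M.~T. Anderson, \emph{Complete minimal varieties in hyperbolic space},
Invent. Math. \textbf{69} (1982).

\bibitem{And83} M.~T. Anderson, \emph{The Dirichlet problem at infinity for manifolds
of negative curvature}, J. Differential Geom. \textbf{18} (1983).

\bibitem{ATU} M.~Arnaudon, A.~Thalmaier and S.~Ulsamer, \emph{Existence of non-trivial
harmonic functions on Cartan-Hadamard manifolds of unbounded curvature}, Math. Z.
\textbf{263} (2009).

\bibitem{BL} V.~Bangert and U.~Lang, \emph{Trapping quasiminimizing submanifolds in
spaces of negative curvature}, Comment. Math. Helv. \textbf{71} (1996).

\bibitem{BM} I.~Birindelli and R.~Mazzeo, \emph{Symmetry for solutions of two-phase
semilinear elliptic equations on hyperbolic space}, Indiana Univ. Math. J. \textbf{58}
(2009).

\bibitem{BO} R.~L. Bishop and B.~O'Neill, \emph{Manifolds of negative curvature},
Trans. Amer. Math. Soc. \textbf{145} (1969).

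\bibitem{Borbely} A.~Borb\'ely, \emph{The nonsolvability of the Dirichlet problem on
negatively curved manifolds}, Differential Geom. Appl. \textbf{8} (1998).

\bibitem{CC} L.~A. Caffarelli and A.~C\'ordoba, \emph{Uniform convergence of a singular
perturbation problem}, Comm. Pure Appl. Math. \textbf{48} (1995).

\bibitem{CCE} A.~Carlotto, O.~Chodosh and M.~Eichmair, \emph{Effective versions of the
positive mass theorem}, Invent. Math. \textbf{206} (2016).

\bibitem{CHR} J.-B. Casteras, I.~Holopainen and J.~B. Ripoll, \emph{Convexity at
infinity in Cartan-Hadamard manifolds and applications to the asymptotic Dirichlet and
Plateau problems}, Math. Z. \textbf{290} (2018).

\bibitem{CEG} D.~Chen, A.~Erchenko and A.~Gogolev, \emph{Riemannian Anosov extension
and applications}, arXiv:2009.13665.

\bibitem{Gromov} M.~Gromov, \emph{Foliated Plateau problem, part I: minimal varieties},
Geom. Funct. Anal. \textbf{1} (1991).

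\bibitem{HR} I.~Holopainen and J.~Ripoll, \emph{Nonsolvability of the asymptotic
Dirichlet problem for some quasilinear elliptic PDEs on Hadamard manifolds}, Rev. Mat.
Iberoam. \textbf{31} (2015).

\bibitem{KL} B.~Kleiner and U.~Lang, \emph{Higher rank hyperbolicity}, Invent. Math.
\textbf{221} (2020).

\bibitem{Lang} U.~Lang, \emph{The asymptotic Plateau problem in Gromov hyperbolic
manifolds}, Calc. Var. Partial Differential Equations \textbf{16} (2003).

\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational
problems}, Cambridge University Press, 2012.

\bibitem{Modica79} L.~Modica, \emph{$\Gamma$-convergence to minimal surfaces problem
and global solutions of $\Delta u=2(u^3-u)$}, in: Recent methods in nonlinear analysis
(Rome, 1978), Pitagora, 1979.

\bibitem{Modica87} L.~Modica, \emph{The gradient theory of phase transitions and the
minimal interface criterion}, Arch. Rational Mech. Anal. \textbf{98} (1987).

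\bibitem{M1} B.~Mramor, \emph{Minimisers of the Allen-Cahn equation and the asymptotic
Plateau problem on hyperbolic groups}, arXiv:1508.06751.

\bibitem{M2} B.~Mramor, \emph{Minimisers of the Allen-Cahn equation on hyperbolic
graphs}, arXiv:1601.06271.

\bibitem{PP} A.~Pisante and M.~Ponsiglione, \emph{Phase transitions and minimal
hypersurfaces in hyperbolic space}, Comm. Partial Differential Equations \textbf{36}
(2011).

\bibitem{SY} R.~Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with
positive Ricci curvature and scalar curvature}, in: Seminar on Differential Geometry,
Princeton University Press, 1982.

\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory}, Australian
National University, 1983.

\bibitem{Sullivan} D.~Sullivan, \emph{The Dirichlet problem at infinity for a
negatively curved manifold}, J. Differential Geom. \textbf{18} (1983).

\bibitem{Valdinoci} E.~Valdinoci, \emph{Plane-like minimizers in periodic media: jet
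flows and Ginzburg-Landau-type functionals}, J. Reine Angew. Math. \textbf{574} (2004).

\bibitem{White} B.~White, \emph{The maximum principle for minimal varieties of
arbitrary codimension}, Comm. Anal. Geom. \textbf{18} (2010).

\end{thebibliography}
\end{small}

\end{document}
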